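\documentclass[12pt, reqno]{amsart}
\usepackage{amssymb, amsmath, amsthm}

\title[Centers That Are Neither Liouvillian nor Reversible]{Polynomial Centers That Are Neither Liouvillian nor Reversible}
\author{Claude}
\date{Autonomous unpublished manuscript}


\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{Def}{Definition}
\newtheorem{cor}{Corollary}[section]
\newtheorem*{MP}{Theorem of Mendes and Pereira}

\newcommand{\Integers}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}^2}
\newcommand{\RR}{\mathbb{R}^2}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cpone}{\mathbb{CP}^1}
\newcommand{\cptwo}{\mathbb{CP}^2}
\newcommand{\Disc}{\mathbb{D}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\e}{\varepsilon}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\begin{abstract}
Two mechanisms are known to produce a center of a planar polynomial
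vector field: a Liouvillian first integral and an algebraic symmetry.
A conjecture going back to \.Zo\l\c{a}dek asserts that there is no
other. We disprove it for vector fields of degree four and higher. We
write down a quartic system with integer coefficients and a
nondegenerate center that has no Liouvillian first integral and no
algebraic symmetry preserving its orbits. It is not a pull-back of a
Riccati equation either. The monodromy group of its first integral is
the Hilbert modular group of $\mathbb{Q}(\sqrt5)$. Centers of this
kind form families with about $n^2/8$ parameters in degree $n$. For
every $n\geq4$ they lie on irreducible components of the center
variety whose very general member is neither Liouvillian nor
rationally reversible. The cubic case of the conjecture remains open.
\end{abstract}

\maketitle

\section{Introduction}

Much of what is known about limit cycles of planar polynomial vector
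fields has been learned by breaking continuous families of closed
orbits. This is the subject of the infinitesimal Hilbert's 16th
problem \cite{BNY}, \cite{I02}, and it is the source of the recent
quartic lower bound for the Hilbert numbers \cite{Lu}. The same is
true in the complex domain, where the multi-fold limit cycles of
Dimitrov \cite{Di} appear in perturbations $dH+\e\omega=0$ of a
foliation all of whose cycles have trivial Poincar\'e map. Every study
of this kind begins with the choice of an unperturbed system. So one
would like to know which polynomial systems have a continuous family
of cycles at all. Near a singular point, this is the center problem of
Poincar\'e.

\begin{Def}
A zero $p$ of a real planar vector field $X$ is a nondegenerate center
if $\det DX(p)\neq0$ and a punctured neighborhood of $p$ is filled
with closed orbits.
\end{Def}

There are two classical reasons for the orbits to close up. The first
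is integrability by quadratures. A function is called
\emph{Liouvillian} if it is obtained from rational functions by
finitely many algebraic operations, exponentiations and integrations
of closed one-forms. Polynomial Hamiltonians, Darboux integrals and
their Schwarz--Christoffel and hyperelliptic generalizations are all
of this kind. We say that $X$ is Liouvillian if it has a nonconstant
Liouvillian first integral. Such fields are described by a theorem of
Singer \cite{Si}.

\begin{thm}[Singer]\label{thm-singer}
If a polynomial vector field $X$ is Liouvillian and
$\omega=i_X(dx\wedge dy)$, then there is a closed rational one-form
$\eta$ such that $d\omega=\eta\wedge\omega$.
\end{thm}

The second reason is symmetry. When a nonsingular foliation is pulled
back by a map that folds the plane, an arc with both ends on the image
of the fold lifts to a closed orbit. Centers obtained in this way from
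algebraic maps are called \emph{reversible}, or more generally
\emph{reducible}. The precise definitions are given in Section
\ref{preliminaries}.

All quadratic centers are Liouvillian, by the work of Dulac \cite{Du}.
The centers of polynomial Li\'enard systems come from algebraic
symmetries \cite{Ch}. \.Zo\l\c{a}dek, who classified reversible cubic
centers \cite{Z94}, \cite{Z96}, conjectured that the two mechanisms
explain everything. His conjecture is most often quoted for cubic
systems. Its version for arbitrary degree is discussed in \cite{CL},
\cite{CS} and \cite{GL}. We are concerned with the following
questions. \vspace{2mm}

\noindent (1) {\em Is every nondegenerate center of a polynomial
vector field either Liouvillian or due to an algebraic symmetry?}
\vspace{1.5mm}

\noindent (2) {\em If not, is this at least true for the generic
member of each irreducible component of the variety of centers?}
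\vspace{1.5mm}

\noindent (3) {\em What is the least degree in which another mechanism
occurs?} \vspace{2mm}

We answer the first two questions in the negative. The system
\begin{equation}\label{quartic}
\begin{aligned}
\dot x&=9y^2-36xy+43x^3+14x^2y-12xy^2-45x^4+27x^3y,\\
\dot y&=-60y^2+55x^2y+60xy^2-15y^3+20x^4-105x^3y+45x^2y^2
\end{aligned}
\end{equation}
has a nondegenerate center at the point $(3/2,3/2)$, and we prove that
neither mechanism accounts for it. The orbits close up because the
system has a first integral built from two solutions of an integrable
linear system in two variables. Quadratures and symmetries are both
excluded by the monodromy of this linear system.

The closest earlier work belongs to the theory of holomorphic
foliations. It is well known that a codimension one foliation of a
threefold cuts out a foliation with Morse singular points on a generic
surface; see for instance \cite{CLN}. It is also known that Hilbert
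modular surfaces carry transversely projective foliations which do not
come from Riccati equations. Corlette and Simpson \cite{CoSi} and
Loray, Pereira and Touzet \cite{LPT} showed that quotients of
polydiscs are essentially the only source of such foliations. The
plane model of a Hilbert modular surface that we use is due to Mendes
and Pereira \cite{MP}, and its projective structure is studied in
\cite{LP}. Our linear system is a form of the rank two system attached
to the icosahedral Frobenius manifold, which is related to the
algebraic Painlev\'e solutions of Dubrovin and Mazzocco \cite{DM}.
What we add is that these objects yield real centers, already in
degree four, and a proof that those centers have no hidden symmetry
and are not degenerations of the classical ones.

The third question is not settled here. By Dulac's theorem and by
(\ref{quartic}), the answer is three or four. In particular, the
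conjecture remains open for cubic systems.

\section{Main Results}

\subsection{Preliminaries}\label{preliminaries}

A holomorphic function on a connected open subset of $\CC$ is
\emph{algebraic} if it is algebraic over the field $\cc(x,y)$. A map
is algebraic if its components are. Compositions and local inverses of
algebraic maps of rank two are algebraic. The \emph{complex orbit} of
a point is its orbit under the flow with complex time.

Several notions of symmetric center are in use, and we treat the
following three.

\begin{Def}\label{def-reversible}
Let $p$ be a nondegenerate center of a real polynomial vector field
$X$. \vspace{1.5mm}

\noindent {\em 1.} The center is algebraically reversible if there is
a real algebraic involution of a neighborhood of $p$, other than the
identity, that fixes $p$ and takes orbits to orbits. \vspace{1.5mm}

\noindent {\em 2.} The center is algebraically reducible if there are
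a real algebraic map $\varphi$ from a neighborhood of $p$ to the
plane, with Jacobian not identically zero, and a real analytic
function $g$ with $dg\neq0$ near $\varphi(p)$, such that
$g\circ\varphi$ is constant on the orbits of $X$.
\end{Def}

\begin{Def}\label{def-rational}
A zero $p$ of a real or complex polynomial vector field $X$ is
rationally reversible if there are a dominant rational map
$\varphi:\CC\dashrightarrow\cptwo$ and an algebraic curve $C\ni p$
with two properties. \vspace{1.5mm}

\noindent {\em 1.} If $\varphi$ is a local isomorphism at $z$ and $z'$
and $\varphi(z)=\varphi(z')$, then the vectors $d\varphi(X(z))$ and
$d\varphi(X(z'))$ are collinear. \vspace{1.5mm}

\noindent {\em 2.} The map $\varphi$ is ramified along $C$, and no
component of $C$ is contracted by $\varphi$ or is invariant under $X$.
\end{Def}

Definition \ref{def-rational} includes the rationally reversible
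centers of \cite{Z94}, for which $C$ is the fold curve.

Our vector fields are built from the following data. Let
\begin{equation}\label{VW}
\begin{aligned}
V&=(8x+y-9x^2)\,\partial_x+(20y-15xy-5x^2)\,\partial_y,\\
W&=(4y-3xy-x^2)\,\partial_x+(20xy-5y^2-15x^3)\,\partial_y,
\end{aligned}
\end{equation}
and consider the polynomials
\begin{equation}\label{polys}
\begin{gathered}
a=2(y-x),\qquad b=12(1-x),\qquad m=6(2x+2y-3x^2-xy),\\
r=6(2x^2-2y+6xy-y^2-5x^3),\\
Q=y^3+(5x^2-4y)^2-20xy^2+45x^3y-27x^5.
\end{gathered}
\end{equation}
Denote by $U$ the complement of the quintic $\{Q=0\}$ in $\CC$. To an
arbitrary polynomial $s\in\cc[x,y]$ we associate the polynomial vector
field
\begin{equation}\label{Xs}
X_s=B_sV-A_sW,\qquad A_s=m+Vs-bs,\qquad B_s=r+Ws-s^2.
\end{equation}

Let $K=\mathbb{Q}(\sqrt5)$, let $\mathcal{O}$ be its ring of integers,
and let $\Gamma=PSL_2(\mathcal{O})$ be the Hilbert modular group. It
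acts faithfully on $\cpone$ by M\"obius transformations.

\subsection{Main Theorems and Statements}

The first theorem describes the complex foliations defined by the
fields $X_s$.

\begin{thm}\label{thm-main}
For every $s\in\cc[x,y]$ the field $X_s$ is not identically zero and
has the following properties. \vspace{1.5mm}

\noindent {\em 1.} It has a nonconstant multivalued holomorphic first
integral $f:U\to\cpone$ with monodromy group $\Gamma$. \vspace{1.5mm}

\noindent {\em 2.} It is not Liouvillian. \vspace{1.5mm}

\noindent {\em 3.} It is not a pull-back of a Riccati equation. That
is, it annihilates no form $dw-(c_0(t)+c_1(t)w+c_2(t)w^2)\,dt$ in
which $t,w\in\cc(x,y)$ are independent and the $c_i$ are rational.
\vspace{1.5mm}

\noindent {\em 4.} Let $\sigma$ be an algebraic map with values in
$\CC$. If $\sigma(z)$ lies on the complex orbit of $z$ for all $z$ in
a nonempty open subset of $\CC$ or of $\RR$, then $\sigma$ is the
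identity.
\end{thm}

The second theorem gives the counterexample.

\begin{thm}\label{thm-center}
Let $s$ be real, and let $p\in U\cap\RR$ be a zero of $X_s$ with
$\det DX_s(p)>0$. Then $p$ is a nondegenerate center. It is not
Liouvillian, not algebraically reversible, not algebraically reducible
and not rationally reversible.

For $s=\frac83x-2y$ the field $\frac94X_s$ is the quartic system
{\em (\ref{quartic})}, and $p=(3/2,3/2)$ is such a zero.
\end{thm}

We call the centers of Theorem \ref{thm-center} \emph{modular}. The
last theorem shows that they are numerous and that they lie apart from
the classical ones. The \emph{center variety} $\mathcal{C}_n$ is the
set of pairs $(X,p)$, where $X$ is a complex polynomial vector field
of degree at most $n$ and $p$ is a zero of $X$ with $\det DX(p)\neq0$
at which $X$ has a holomorphic Morse first integral. It is a
quasi-affine algebraic variety, defined by the vanishing of the trace
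and of the Lyapunov quantities \cite{CL}, \cite{IY}.

\begin{thm}\label{thm-families}
{\em 1.} For every $k\geq2$ there is a nonempty open set of real
polynomials $s$ of degree at most $k$ for which $X_s$ has a modular
center. These fields have degree at most $2k+2$ and define pairwise
distinct foliations, which thus depend on $(k+1)(k+2)/2$ parameters.
\vspace{1.5mm}

\noindent {\em 2.} Let $n\geq4$, and take any irreducible component of
$\mathcal{C}_n$ that contains a modular center, for instance
{\em (\ref{quartic})}. Outside a countable union of proper
subvarieties, its members are neither Liouvillian nor rationally
reversible.
\end{thm}

Here is the plan of the proofs. In Section \ref{section-linear} we
check that the equations $Vu=-\frac b2u$ and $W^2u=ru$ are compatible.
The first integral of $X_s$ is the ratio of the values of $Wu+su$ on
two solutions. It is holomorphic at every point of $U$, including the
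zeroes of $X_s$, and this produces the centers. That part is an
elementary computation.

In Section \ref{section-monodromy} we identify the ratio of the two
solutions with one of the two uniformizing coordinates of the Hilbert
modular surface. Both coordinates take values in the upper half-plane,
so Liouville's theorem becomes available on algebraic curves and
surfaces. In Section \ref{section-absence} we show that a symmetry
preserving $f$ preserves the monodromy, hence both coordinates, and is
therefore trivial. Section \ref{section-centers} applies these facts
to real centers and to their deformations.

\section{The Linear System and the First Integral}\label{section-linear}

\subsection{An Integrable Linear System}

The construction rests on four polynomial identities.

\begin{lem}\label{lemma-identities}
The data {\em (\ref{VW})} and {\em (\ref{polys})} satisfy
\begin{gather}
V\wedge W=-5Q\,\partial_x\wedge\partial_y,\qquad [V,W]=aV+bW,
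\label{id-one}\\
Wb+ab=-2m,\qquad Wm+am=Vr-2br. \label{id-two}
\end{gather}
The curve $\{Q=0\}$ is invariant under $V$ and $W$.
\end{lem}

\begin{proof}
The determinant of $V$ and $W$ equals
$$5\bigl[(8x+y-9x^2)(4xy-y^2-3x^3)-(4y-3xy-x^2)^2\bigr]=-5Q.$$
Both $[V,W]$ and $aV+bW$ have the components
\begin{gather*}
48y-28x^2-70xy+2y^2+30x^3+18x^2y,\\
200xy-20y^2-170x^3-220x^2y+30xy^2+180x^4.
\end{gather*}
Next, $Wb+ab=-24x-24y+36x^2+12xy=-2m$, and
\begin{equation}\label{Wm}
\tfrac16(Wm+am)=8y-6x^2+10xy-10y^2-18x^3-5x^2y+6xy^2+15x^4.
\end{equation}
The operator $L=V-2b$ acts on the monomials of $r$ as follows:
\begin{gather*}
L(y)=9xy-4y-5x^2,\qquad L(x^2)=2xy-8x^2+6x^3,\\
L(xy)=4xy+y^2-5x^3,\qquad L(y^2)=16y^2-6xy^2-10x^2y,\\
L(x^3)=3x^2y-3x^4.
\end{gather*}
Adding up, we find that $\frac16L(r)$ equals the right hand side of
(\ref{Wm}).

Finally, the Lie derivatives of $V\wedge W$ along $V$ and $W$ give
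$VQ=(\dv V+b)Q$ and $WQ=(\dv W-a)Q$, which proves the last claim.
\end{proof}

It follows that a complex orbit of $X_s$ that meets $U$ stays in $U$.
Consider on $U$ the linear system
\begin{equation}\label{linear}
Vu=-\tfrac b2\,u,\qquad W^2u=ru.
\end{equation}

\begin{lem}\label{lemma-linear}
Near any point $z\in U$, system {\em (\ref{linear})} has a unique
solution with prescribed values of $u(z)$ and $Wu(z)$. This solution
continues analytically along every path in $U$, and it is real if $z$
and the prescribed values are real. It satisfies
\begin{equation}\label{VWu}
V(Wu)=mu+\tfrac b2\,Wu.
\end{equation}
For any two solutions, the Wronskian $u_2Wu_1-u_1Wu_2$ is constant.
\end{lem}

\begin{proof}
Equation (\ref{VWu}) follows from $V(Wu)=W(Vu)+aVu+bWu$ and from the
first identity in (\ref{id-two}). Hence (\ref{linear}) is equivalent
to the system $V\xi=M\xi$, $W\xi=N\xi$ for the column $\xi=(u,Wu)$,
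where
$$M=\begin{pmatrix}-b/2&0\\ m&b/2\end{pmatrix},\qquad
N=\begin{pmatrix}0&1\\ r&0\end{pmatrix}.$$
Since $V$ and $W$ are independent on $U$, this is a holomorphic linear
Pfaffian system on $U$ with real coefficients. Its integrability
condition is $V(N)-W(M)+NM-MN=aM+bN$, that is,
$$\begin{pmatrix}m+\frac12Wb&b\\ Vr-Wm-br&-m-\frac12Wb\end{pmatrix}
=\begin{pmatrix}-\frac12ab&b\\ am+br&\frac12ab\end{pmatrix}.$$
This is exactly (\ref{id-two}), so the Frobenius theorem applies. The
Wronskian is constant because $M$ and $N$ have zero trace.
\end{proof}

\subsection{Construction of the First Integral}

Call a basis of solutions $u_1,u_2$ \emph{normalized} if
$u_2Wu_1-u_1Wu_2=1$. For such a basis put
$$v_i=Wu_i+su_i,\qquad f=\frac{v_1}{v_2},\qquad \tau=\frac{u_1}{u_2}.$$
We have $u_2v_1-u_1v_2=1$, so $v_1$ and $v_2$ have no common zeroes.
Thus $f$ is a multivalued holomorphic map from $U$ to $\cpone$. A
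change of normalized basis acts on $f$ and $\tau$ by one and the same
M\"obius transformation.

\begin{lem}\label{lemma-integral}
Wherever $v_2\neq0$ we have
\begin{equation}\label{hamiltonian}
X_s=5Qv_2^2\,(f_y\,\partial_x-f_x\,\partial_y).
\end{equation}
Moreover, if $v_2\not\equiv0$ then
\begin{equation}\label{formula-f}
f=\tau+\frac{2(W\tau)^2}{2s\,W\tau-W^2\tau},
\end{equation}
and the denominator vanishes identically if and only if $v_2$ does.
\end{lem}

\begin{proof}
From (\ref{linear}) and (\ref{VWu}) we obtain
$$Vv_i=\tfrac b2\,v_i+A_su_i,\qquad Wv_i=sv_i+B_su_i.$$
Therefore $Vf=-A_s/v_2^2$ and $Wf=-B_s/v_2^2$, so that
$X_s=v_2^2\bigl((Vf)W-(Wf)V\bigr)$. Together with (\ref{id-one}), this
gives (\ref{hamiltonian}).

For the second claim, note that $f-\tau=1/(u_2v_2)$ and
$W\tau=u_2^{-2}$. Hence
$$u_2v_2=\tfrac12W(u_2^2)+su_2^2
=\frac{2s\,W\tau-W^2\tau}{2(W\tau)^2},$$
as required.
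\end{proof}

\begin{cor}\label{cor-center}
If $s$ is real, then every zero $p\in U\cap\RR$ of $X_s$ with
$\det DX_s(p)>0$ is a nondegenerate center. For a suitable real basis,
$f$ has a nondegenerate extremum at $p$.
\end{cor}

\begin{proof}
Choose a real normalized basis near $p$ with $v_2(p)\neq0$. By
(\ref{hamiltonian}), the real function $f$ has a critical point at
$p$, and the determinant of its Hessian has the sign of
$\det DX_s(p)$. So the Hessian is definite, and the nearby level
curves of $f$ are closed orbits.
\end{proof}

\section{Monodromy of the First Integral}\label{section-monodromy}

\subsection{The Modular Covering}

Let $\HH$ be the upper half-plane. The group $\Gamma$ acts on $\HH^2$
by $\gamma(\tau_1,\tau_2)=(\gamma\tau_1,\gamma'\tau_2)$, where
$\gamma'$ is the Galois conjugate of $\gamma$. The quotient
$\HH^2/\Gamma$ is a quasi-projective surface, and its rational
functions are exactly the $\Gamma$-invariant meromorphic functions on
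$\HH^2$; see \cite{vdG}. The foliations $d\tau_1=0$ and $d\tau_2=0$
descend to the two \emph{modular foliations} of this surface. We use
the following result from \cite{MP}.

\begin{MP}
There is a birational map from $\HH^2/\Gamma$ to the plane with
coordinates $(x,\mathsf{y})$ that takes one of the modular foliations
to
$$(80\mathsf{y}-60x\mathsf{y}-80x^2)\,dx
+(36x^2-\mathsf{y}-32x)\,d\mathsf{y}=0.$$
\end{MP}

After the substitution $\mathsf{y}=4y$, this is the foliation tangent
to $V$. Interchanging the factors of $\HH^2$ if necessary, we may
assume that it corresponds to $d\tau_1=0$. We thus obtain a
meromorphic map $\Pi:\HH^2\dashrightarrow\CC$ that identifies
$\cc(x,y)$ with the field of $\Gamma$-invariant meromorphic functions.
Rational vector fields lift to $\Gamma$-invariant meromorphic vector
fields, which we denote by the same letters. Then $V\tau_1=0$ and
$W\tau_1\not\equiv0$.

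Fix a nonempty Zariski open set $Y\subset U$ over which $\Pi$ is a
connected unramified covering with deck group $\Gamma$.

For a vector field $\partial$ and a function $g$ with
$\partial g\not\equiv0$, write
$$S_\partial(g)=\partial\Bigl(\frac{\partial^2g}{\partial g}\Bigr)
-\frac12\Bigl(\frac{\partial^2g}{\partial g}\Bigr)^2.$$
If $\{\psi\}$ denotes the Schwarzian derivative of a function $\psi$
of one variable, then
\begin{equation}\label{chain}
S_\partial(\psi\circ g)=\{\psi\}(g)\,(\partial g)^2+S_\partial(g).
\end{equation}

\begin{lem}\label{lemma-tau}
For a suitable normalized basis, $u_1/u_2=\tau_1$.
\end{lem}

\begin{proof}
Take any normalized basis near a point of $Y$, and use
$(\tau_1,\tau_2)$ as local coordinates there. By (\ref{linear}), the
ratio $\tau=u_1/u_2$ satisfies $V\tau=0$ and $S_W(\tau)=-2r$. Hence
$\tau=\psi(\tau_1)$ for some $\psi$, and
$$\{\psi\}(\tau_1)=\frac{-2r-S_W(\tau_1)}{(W\tau_1)^2}.$$
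The right hand side is meromorphic on all of $\HH^2$. It is
independent of $\tau_2$ on an open set, and hence everywhere. So it is
a meromorphic function $h(\tau_1)$ on $\HH$.

The numerator is $\Gamma$-invariant by (\ref{chain}). Consequently
$h(\tau_1+\nu)=h(\tau_1)$ for all $\nu\in\mathcal{O}$, and
$h(-1/\tau_1)=\tau_1^4h(\tau_1)$. Since $\mathcal{O}$ is dense in
$\rr$, the first relation makes $h$ constant, and the second makes it
zero. Thus $\psi$ is a M\"obius transformation, and a change of basis
removes it.
\end{proof}

From now on we use this basis, unless a real one is asked for. Let
$\tilde U$ be the universal cover of $U$.

\begin{cor}\label{cor-period}
There are a surjective homomorphism $\rho:\pi_1(U)\to\Gamma$ and a
$\rho$-equivariant holomorphic map
$T=(\tau_1,\tau_2):\tilde U\to\HH^2$ whose branches over $Y$ are the
local inverses of $\Pi$. The monodromy of $f$ is $\rho$.
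\end{cor}

\begin{proof}
The covering $\Pi$ gives a surjection $\pi_1(Y)\to\Gamma$. By Lemma
\ref{lemma-tau}, this is the projective monodromy of (\ref{linear}),
so it factors through $\pi_1(U)$ and is also the monodromy of $f$.
Hence the inverse of $\Pi$ is single-valued on the preimage of $Y$ in
$\tilde U$. As $\HH$ is isomorphic to a disc, the Riemann extension
theorem and the maximum principle extend it to a map
$\tilde U\to\HH^2$.
\end{proof}

\begin{lem}\label{lemma-equivariant}
In the coordinates $(\tau_1,\tau_2)$, the first integral $f$ extends
to a nonconstant meromorphic function on $\HH^2$ with
$f\circ\gamma=\gamma\circ f$ for all $\gamma\in\Gamma$. If $\partial$
is a rational vector field with $\partial f\not\equiv0$, then
$S_\partial(f)\in\cc(x,y)$.
\end{lem}

\begin{proof}
If $f$ were constant, its value would be fixed by the monodromy group
$\Gamma$, which has no fixed point in $\cpone$. In particular
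$v_2\not\equiv0$, and (\ref{formula-f}) with $\tau=\tau_1$ gives the
extension. The equivariance holds over $Y$ by Corollary
\ref{cor-period}, and hence everywhere. By (\ref{chain}), the
meromorphic function $S_\partial(f)$ is $\Gamma$-invariant, so it is
rational.
\end{proof}

\subsection{Algebraic Curves and Equivariant Maps}

We need two consequences of Liouville's theorem, which we use in the
following form: a plurisubharmonic function that is bounded above on a
connected smooth quasi-projective variety is constant.

Let $C\subset\CC$ be an irreducible algebraic curve that meets $U$,
and let $C^\circ$ be the normalization of $C\cap U$. The
\emph{monodromy group} of $C$ is the image $\Lambda\subset\Gamma$ of
$\pi_1(C^\circ)$ under $\rho$.

\begin{lem}\label{lemma-curves}
If $\Lambda$ fixes a point of $\cpone$, then the branches of $T$ are
constant along $C$. In that case $C$ is tangent to $V$ and does not
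meet $Y$. This applies whenever a branch of $f$ is constant along a
germ of $C$.
\end{lem}

\begin{proof}
Regard $\tau_1$ and $\tau_2$ as functions on the universal cover of
$C^\circ$.

Suppose first that $\Lambda$ contains a parabolic element. Then the
fixed point lies in $K\cup\{\infty\}$. After acting on $\HH^2$ by an
element of $SL_2(K)$, we may assume that it is $\infty$. The elements
of $\Lambda$ become upper triangular. Their diagonal entries are
mutually inverse algebraic integers of $K$, so they have norm $\pm1$.
Hence $(\im\tau_1\,\im\tau_2)^{1/2}$ is single-valued on $C^\circ$. As
the geometric mean of two positive harmonic functions, it is positive
and superharmonic, and therefore constant. But
$$\Delta\log(\im\tau_1\,\im\tau_2)
=-\frac{|\tau_1'|^2}{(\im\tau_1)^2}-\frac{|\tau_2'|^2}{(\im\tau_2)^2},$$
so $\tau_1$ and $\tau_2$ are constant.

Now suppose that $\Lambda$ has no parabolic elements. The commutator
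of two transformations with a common fixed point is parabolic or
trivial, so $\Lambda$ is abelian. Its Galois conjugate is also abelian
and without parabolic elements. On each factor of $\HH^2$ the group is
thus conjugate to a group of rotations of the disc or to a group of
dilations of the half-plane. In the corresponding coordinate, the
modulus or the argument of $\tau_j$ is a bounded subharmonic function
on $C^\circ$. Again $\tau_1$ and $\tau_2$ are constant.

The function $\tau_1=u_1/u_2$ is a submersion whose level curves are
tangent to $V$, and $T$ is a local isomorphism over $Y$. This gives
the second claim. For the last one, the constant value of $f$ is fixed
by $\Lambda$.
\end{proof}

\begin{cor}\label{cor-no-algebraic}
The field $X_s$ has no nonconstant algebraic first integral.
\end{cor}

\begin{proof}
Its level curves would be algebraic, $f$ would be constant along them,
and some of them would meet $Y$.
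\end{proof}

The next lemma is a special case of well known rigidity theorems for
period maps, which go back to Borel and Narasimhan \cite{BN}. We
include a direct proof.

\begin{lem}\label{lemma-rigidity}
Let $Z$ be a connected smooth quasi-projective variety with universal
cover $\tilde Z$. Let $g_1,g_2:\tilde Z\to\HH$ be holomorphic maps,
equivariant with respect to the same homomorphism
$\pi_1(Z)\to PSL_2(\rr)$. If $g_1$ is not constant, then $g_1=g_2$.
\end{lem}

\begin{proof}
If two points $\alpha,\beta$ of the unit disc $\Disc$ are at
hyperbolic distance $d>0$, then
$$\sinh^2\frac d2=\frac{|\alpha-\beta|^2}{(1-|\alpha|^2)(1-|\beta|^2)}
\geq\frac{|\alpha-\beta|^2}{\bigl(1-\frac14|\alpha-\beta|^2\bigr)^2},$$
with equality exactly when $\alpha=-\beta$. In other words,
$|\alpha-\beta|\leq2\tanh(d/4)$, with the same case of equality. It
follows that
$$\delta:=2\tanh\frac{d(g_1,g_2)}4
=\max_\Psi|\Psi\circ g_1-\Psi\circ g_2|,$$
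where $\Psi$ runs over the conformal isomorphisms $\HH\to\Disc$. So
the continuous function $\delta$ is plurisubharmonic. It is bounded
and descends to $Z$, and hence it is constant.

Suppose that $\delta>0$, and choose $\Psi$ realizing the maximum at
one point. By the maximum principle, $\Psi\circ g_1-\Psi\circ g_2$ is
constant. Then $\Psi$ realizes the maximum at every point, which
forces $\Psi\circ g_1=-\Psi\circ g_2$. Thus $g_1$ is constant, a
contradiction.
\end{proof}

\section{Absence of Quadratures and of Symmetries}\label{section-absence}

\subsection{First Integrals with Rational Schwarzian Derivative}

Let $\partial$ be a rational vector field with $\partial f\not\equiv0$.
The two lemmas of this subsection follow the standard argument for the
uniqueness of a transverse projective structure; compare \cite{LP} and
\cite{Sc}.

\begin{lem}\label{lemma-affine}
Let $h=\mu\circ f$, where $\mu$ is a M\"obius transformation. Then the
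function $\partial^2h/\partial h$ is not algebraic.
\end{lem}

\begin{proof}
The function $\nu=\partial^2h/\partial h$ is meromorphic on $\HH^2$.
Suppose that it is algebraic. Its translates under $\Gamma$ are roots
of one polynomial with invariant coefficients, so $\nu$ is invariant
under a subgroup $\Gamma_0$ of finite index. For $\gamma\in\Gamma_0$
we have $h\circ\gamma=\lambda\circ h$ with
$\lambda=\mu\gamma\mu^{-1}$, and therefore
$$0=\nu\circ\gamma-\nu=\frac{\lambda''(h)}{\lambda'(h)}\,\partial h.$$
So $\lambda$ is affine, which means that $\Gamma_0$ fixes the point
$\mu^{-1}(\infty)$. But for some integer $k\geq1$ the group $\Gamma_0$
contains $\tau\mapsto\tau+k$ and $\tau\mapsto\tau/(k\tau+1)$, and
these have no common fixed point.
\end{proof}

\begin{lem}\label{lemma-unique}
Let $g$ be a nonconstant local first integral of $X_s$ such that
$S_\partial(g)$ is rational. Then $g=\mu\circ f$ for a M\"obius
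transformation $\mu$.
\end{lem}

\begin{proof}
Near a generic point we can write $g=\psi(f)$. By (\ref{chain}) and
Lemma \ref{lemma-equivariant}, the function
$$\kappa=\{\psi\}(f)\,(\partial f)^2=S_\partial(g)-S_\partial(f)$$
is rational. We have to show that $\kappa\equiv0$.

Suppose not. Near a generic point choose $\chi$ with
$(\chi')^2=\{\psi\}$, and put $w=\chi(f)$. Then
$(\partial w)^2=\kappa$. Hence
$\partial^2w/\partial w=\partial\kappa/(2\kappa)$ is rational, and so
is $S_\partial(w)$. Write $f=\theta(w)$. The function
$$\{\theta\}(w)=\frac{S_\partial(f)-S_\partial(w)}{\kappa}$$
is rational and is a first integral. By Corollary
\ref{cor-no-algebraic} it is a constant, which we write as $-c^2/2$.

Therefore some M\"obius transform $h$ of $f$ equals $e^{cw}$ if
$c\neq0$, and equals $w$ if $c=0$. In both cases
$$\frac{\partial^2h}{\partial h}
=\frac{\partial\kappa}{2\kappa}+c\sqrt\kappa$$
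is algebraic, contrary to Lemma \ref{lemma-affine}.
\end{proof}

\subsection{Proof of Theorem \ref{thm-main}}

The nonvanishing of $X_s$ and point 1 follow from (\ref{hamiltonian}),
Corollary \ref{cor-period} and Lemma \ref{lemma-equivariant}.

For point 2, suppose that $X_s$ is Liouvillian, and take $\omega$ and
$\eta$ from Theorem \ref{thm-singer}. Near a generic point write
$\eta=dR/R$. The form $\omega/R$ is closed, so it equals $dg$ for a
local first integral $g$. The function
$$\frac{\partial^2g}{\partial g}
=\frac{\partial(\omega(\partial))}{\omega(\partial)}-\eta(\partial)$$
is rational, and hence so is $S_\partial(g)$. By Lemma
\ref{lemma-unique}, $g$ is a M\"obius transform of $f$. This
contradicts Lemma \ref{lemma-affine}.

For point 3, suppose that $X_s$ is such a pull-back. Near a generic
point $z\in Y$, the Riccati equation has a first integral $g$ that is
a M\"obius function of $w$ with coefficients depending on $t$. Let
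$\partial$ be the rational vector field with $\partial t=0$ and
$\partial w=1$. Then $\partial g\not\equiv0$ and $S_\partial(g)=0$, so
$f$ is a M\"obius transform of $g$. Hence $f$ restricts to a
nonconstant rational function on the component $C$ of $\{t=t(z)\}$
through $z$. The monodromy group of $C$ is then trivial. As $C$ meets
$Y$, this contradicts Lemma \ref{lemma-curves}.

It remains to prove point 4. We may assume that $\sigma$ is defined on
a small ball $D\subset Y$ centered at a point of the given open set.
Since orbits do not leave $U$, we may also assume that $\sigma(D)$
lies in a ball $D'\subset U$. Choose branches $f_1$ and $f_2$ of $f$
on $D$ and $D'$.

If $\sigma(z)$ lies on the orbit of $z$, then continuation along the
orbit gives $f_2(\sigma(z))=\gamma f_1(z)$ for some
$\gamma\in\Gamma$. The group $\Gamma$ is countable, so one $\gamma$
serves for a set of points of positive measure in $\CC$ or in $\RR$.
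The equality then holds on all of $D$. Replacing $f_1$ by the branch
$\gamma f_1$, we obtain
\begin{equation}\label{f-sigma}
f_2\circ\sigma=f_1.
\end{equation}
In particular, $\sigma$ is not constant. If its generic rank were one,
then a nonconstant component of $\sigma$ would be an algebraic first
integral, by (\ref{f-sigma}). Corollary \ref{cor-no-algebraic}
excludes this, so the generic rank is two.

The graph of $\sigma$ lies on an irreducible algebraic surface in
$\CC\times\CC$. Let $Z$ be the Zariski open set of its smooth points
at which both projections $pr_1$ and $pr_2$ are local isomorphisms and
take values in $Y$. The set $Z$ is connected and contains an open
piece of the graph. Lift the projections through the covering $\Pi$ to
maps $T_1,T_2:\tilde Z\to\HH^2$. By (\ref{f-sigma}), the lifts can be
chosen so that
$$f\circ T_1=f\circ T_2$$
on an open set, and hence on all of $\tilde Z$.

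Each $T_i$ is equivariant with respect to a homomorphism
$\rho_i:\pi_1(Z)\to\Gamma$. By Lemma \ref{lemma-equivariant}, both
$\rho_1$ and $\rho_2$ give the monodromy of the nonconstant function
$f\circ T_1$. Since $\Gamma$ acts faithfully on $\cpone$, we get
$\rho_1=\rho_2$. An element of $\Gamma$ determines its Galois
conjugate, so $T_1$ and $T_2$ have the same monodromy in each of the
two coordinates of $\HH^2$. These coordinates are nonconstant because
$T_1$ is a local isomorphism. Lemma \ref{lemma-rigidity}, applied to
each coordinate, gives $T_1=T_2$. Thus $pr_1=pr_2$, and $\sigma$ is
the identity. $\square$

\section{Vector Fields with Modular Centers}\label{section-centers}

\subsection{The Quartic Example}

We first translate Theorem \ref{thm-main} into a statement about real
centers, and then carry out the computation for (\ref{quartic}).
\vspace{2mm}

\paragraph{\em Proof of Theorem \ref{thm-center}.}
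The point $p$ is a nondegenerate center by Corollary \ref{cor-center},
and $X_s$ is not Liouvillian by Theorem \ref{thm-main}. Let $f$ now
denote the real Morse first integral at $p$. By point 4 of Theorem
\ref{thm-main}, it is enough to show that each kind of symmetry
produces an algebraic map, other than the identity, that keeps points
on their orbits.

Suppose that the center is algebraically reversible. The involution
permutes the closed orbits near $p$ and preserves their order by
inclusion. An increasing involution of an interval is the identity, so
each orbit is mapped to itself.

Suppose that the center is algebraically reducible, by means of
$\varphi$ and $g$. Complete $g$ to a system of coordinates $(g,\ell)$
near $\varphi(p)$. Restrict $\varphi$ to a small disc that is bounded
by a closed orbit and is mapped into this chart. On the punctured disc
we have $g\circ\varphi=\psi(f)$ with $\psi$ analytic. The image of
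$\varphi$ has interior points, so by Sard's theorem there is a point
$z\neq p$ for which $\varphi(z)$ is a regular value.

On the closed orbit through $z$ the function $g\circ\varphi$ is
constant, while $\ell\circ\varphi$ has nonzero derivative at $z$. So
$\ell\circ\varphi$ takes the same value at another point $z'$ of this
orbit, and $\varphi(z')=\varphi(z)$. Let $\sigma$ be the composition
of $\varphi$ near $z$ with the inverse of $\varphi$ near $z'$. This
map is algebraic, and $\psi(f\circ\sigma)=\psi(f)$. Since
$d(g\circ\varphi)\neq0$ at $z$, the function $\psi$ is injective near
the value $f(z)=f(z')$. Hence $f\circ\sigma=f$, so $\sigma$ keeps the
real points near $z$ on their orbits, although $\sigma(z)\neq z$.

Suppose that the center is rationally reversible, by means of
$\varphi$ and $C$. At a generic point of $C$ the field is transverse
to $C$. There are local coordinates at this point and at its image in
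which
\begin{equation}\label{normal-form}
C=\{\zeta_2=0\},\qquad
\varphi(\zeta_1,\zeta_2)=(\zeta_1,\zeta_2^{\,k}),\qquad k\geq2.
\end{equation}
The map $\sigma(\zeta_1,\zeta_2)=(\zeta_1,e^{2\pi i/k}\zeta_2)$
satisfies $\varphi\circ\sigma=\varphi$, so it is algebraic. It
preserves the foliation by the first condition of Definition
\ref{def-rational}. It fixes the transversal $C$ pointwise, so it
preserves each local leaf. This proves the first part of the theorem.

Now let $s=\frac83x-2y$. We have
\begin{align*}
Vs&=\tfrac{64}3x-\tfrac{112}3y-14x^2+30xy,\\
Ws&=\tfrac{32}3y-\tfrac83x^2-48xy+10y^2+30x^3.
\end{align*}
The terms of highest degree in (\ref{Xs}) cancel, and we are left with
$$A_s=\tfrac43(x-y),\qquad B_s=\tfrac49(5x^2-3xy-3y).$$
Thus
$$\tfrac94X_s=(5x^2-3xy-3y)\,V-3(x-y)\,W,$$
which is (\ref{quartic}) after expansion. Both $A_s$ and $B_s$ vanish
at $p=(3/2,3/2)$, and $Q(p)=-441/32\neq0$. The linear part of
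(\ref{quartic}) at $p$ is
$$\frac98\begin{pmatrix}-55&37\\-95&55\end{pmatrix},$$
whose determinant $\frac{81}{64}\cdot490$ is positive. $\square$

\subsection{Families and Components of the Center Variety}

The main step towards Theorem \ref{thm-families} is to show that a
modular center is not a limit of classical centers of bounded
complexity. Fix $n$. Let $\mathcal{L}_N\subset\mathcal{C}_n$ be the
set of pairs for which the conclusion of Theorem \ref{thm-singer}
holds with $\eta=(P_1dx+P_2dy)/P_0$, where the $P_i$ are polynomials
of degree at most $N$. Let $\mathcal{R}_N\subset\mathcal{C}_n$ be the
set of pairs that are rationally reversible by means of a map and a
curve of degree at most $N$.

\begin{lem}\label{lemma-limit-L}
No modular center lies in the closure of $\mathcal{L}_N$.
\end{lem}

\begin{proof}
Suppose that $\omega_j\to\omega=i_{X_s}(dx\wedge dy)$ and
$d\omega_j=\eta_j\wedge\omega_j$. Write $\eta_j=c_j\hat\eta_j$, where
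$c_j\in\cc$ and $\hat\eta_j$ is a closed form whose numerator and
denominator have coefficient vectors of norm one. Along a subsequence,
$\hat\eta_j$ tends to a nonzero closed rational form $\hat\eta$, and
$c_j$ tends to some $c\in\cc\cup\{\infty\}$.

If $c$ is finite, then $d\omega=c\,\hat\eta\wedge\omega$. If
$c=\infty$, then $\hat\eta\wedge\omega=0$. So $\omega=R\hat\eta$ with
$R$ rational, and $d\omega=(dR/R)\wedge\omega$. Either way $\omega$
satisfies the conclusion of Theorem \ref{thm-singer}, which was shown
to be impossible in the proof of Theorem \ref{thm-main}.
\end{proof}

\begin{lem}\label{lemma-limit-R}
No modular center lies in the closure of $\mathcal{R}_N$.
\end{lem}

\begin{proof}
Suppose that pairs $(X_j,p_j)\in\mathcal{R}_N$, with maps $\varphi_j$
and curves $C_j$, converge to a modular center $(X_s,p)$. We pass to
subsequences freely. The normalized equations of the $C_j$ converge to
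the equation of a curve through $p$. Let $C$ be a component of this
curve that contains $p$. Every point of $C$ is a limit of points of
the curves $C_j$.

We claim that $C$ is not invariant under $X_s$. Otherwise $f$ is
constant on a local branch of $C$ at $p$, and Lemma
\ref{lemma-curves} makes this branch tangent to the nonzero real
vector $V(p)$. But the two branches of the level set of $f$ through
$p$ have non-real tangents, by Corollary \ref{cor-center}.

Choose a smooth point $c\in C\cap U$ at which $X_s$ is transverse to
$C$ and near which the complement of $Y$ is contained in $C$. Flowing
a small disc on $C$ along $X_j$ and along $X_s$, we obtain flow-box
charts $\Phi_j(h,t)$ and $\Phi(h,t)$, defined near the closed unit
bidisc, with $\Phi_j\to\Phi$ and $\Phi(0,0)=c$. The local leaves are
given by $h=\mathrm{const}$. Every local leaf of $\Phi$ meets $Y$, so
by Lemma \ref{lemma-curves} none of them lies on an algebraic curve.

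Let $Z_j\subset\CC\times\CC$ be the closure of the set of pairs of
points at which $\varphi_j$ is a local isomorphism and takes the same
value. It is an algebraic surface, and its degree is bounded in terms
of $N$ by B\'ezout's theorem. Let $E_j$ be the union of the
two-dimensional components of the analytic set
$$\bigl\{(h,t,t')\in\Disc^3\,:\,
(\Phi_j(h,t),\Phi_j(h,t'))\in Z_j\bigr\}.$$
It contains the diagonal $\{t=t'\}$. It also contains the graph of the
local map $\sigma_j\neq id$ constructed from (\ref{normal-form}) at a
generic point of $C_j$ close to $c$.

The surfaces $Z_j$ converge to an algebraic surface $Z$. The sets
$E_j$ have bounded volume, so by Bishop's theorem \cite{Chi} they
converge to an analytic set $E\subset\Disc^3$ of pure dimension two.
Its image under $\Phi\times\Phi$ lies in $Z$. Consider an irreducible
component of $E$. If one of the projections $(h,t)$ and $(h,t')$ has
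generic rank two on it, then an open piece of it is the graph of an
algebraic map that keeps points on their orbits. By Theorem
\ref{thm-main}, the component is the diagonal. If both projections
have smaller rank, then $h$ is constant on the component, which is
therefore the square of a local leaf. That leaf would lie on an
algebraic curve, which is impossible. Hence $E$ is the diagonal.

It follows that the part of $E_j$ where $|h|<\frac12$, $|t|<\frac12$
and $|t'|\leq\frac34$ satisfies $|t'-t|<\e_j$, with $\e_j\to0$. For
large $j$ this part is a finite branched covering of the bidisc of
radius $\frac12$. Let $\beta_j(h,t)$ be the arithmetic mean of the
values $t'$ in the fiber over $(h,t)$. It extends holomorphically
across the branch locus, and $|\beta_j-t|\leq\e_j$. By Cauchy's
estimate, $\beta_j$ is injective as a function of $t$ in the disc
$|t|<\frac14$ when $j$ is large.

On the other hand, for almost every $(h,t)$ the fiber consists of all
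$t'$ with $|t'|\leq\frac34$ such that $\Phi_j(h,t')$ and $\Phi_j(h,t)$
have the same image under $\varphi_j$. This set does not change when
$(h,t)$ is replaced by its image under $\sigma_j$. So
$\beta_j\circ\sigma_j=\beta_j$, although $\sigma_j$ preserves $h$ and
is not the identity. This is a contradiction.
\end{proof}

\vspace{2mm}
\paragraph{\em Proof of Theorem \ref{thm-families}.}
Let $k\geq2$ and $\deg s\leq k$. Then $\deg A_s\leq k+1$ and
$\deg B_s\leq2k$, so $\deg X_s\leq2k+2$. If $s$ is real and close to
$\frac83x-2y$, the nondegenerate zero $(3/2,3/2)$ persists, stays in
$U$ and keeps a positive determinant. So it is a modular center.

Suppose that $X_s$ and $X_{\tilde s}$ define the same foliation, and
let $f$ and $\tilde f$ be their first integrals on $\HH^2$. By Lemmas
\ref{lemma-equivariant} and \ref{lemma-unique}, $\tilde f=\mu\circ f$
for a M\"obius transformation $\mu$. Both functions are equivariant,
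so $\mu$ commutes with $\Gamma$ and is therefore the identity. Formula
(\ref{formula-f}) now gives $s=\tilde s$. This proves point 1.

The sets $\mathcal{L}_N$ and $\mathcal{R}_N$ are defined by polynomial
conditions with quantifiers over points and over polynomials of
bounded degree. By Chevalley's theorem they are constructible, so
their closures in $\mathcal{C}_n$ are algebraic subvarieties. By
Lemmas \ref{lemma-limit-L} and \ref{lemma-limit-R}, each of these
closures meets a component containing a modular center in a proper
subvariety. Every Liouvillian member of the component belongs to some
$\mathcal{L}_N$ by Theorem \ref{thm-singer}, and every rationally
reversible member belongs to some $\mathcal{R}_N$. This proves
point 2. $\square$

\begin{thebibliography}{99}

\bibitem{BNY} G. Binyamini, D. Novikov and S. Yakovenko, \emph{On the
number of zeros of Abelian integrals}, Invent. Math. \textbf{181}
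(2010), 227--289.

\bibitem{BN} A. Borel and R. Narasimhan, \emph{Uniqueness conditions
for certain holomorphic mappings}, Invent. Math. \textbf{2} (1967),
247--255.

\bibitem{CLN} D. Cerveau and A. Lins Neto, \emph{Irreducible
components of the space of holomorphic foliations of degree two in
$\mathbb{CP}(n)$, $n\geq3$}, Ann. of Math. \textbf{143} (1996),
577--612.

\bibitem{Chi} E. M. Chirka, \emph{Complex Analytic Sets}, Kluwer,
1989.

\bibitem{Ch} C. Christopher, \emph{An algebraic approach to the
classification of centers in polynomial Li\'enard systems}, J. Math.
Anal. Appl. \textbf{229} (1999), 319--329.

\bibitem{CL} C. Christopher and C. Li, \emph{Limit Cycles of
Differential Equations}, Birkh\"auser, 2007.

\bibitem{CS} C. Christopher and D. Schlomiuk, \emph{On general
algebraic mechanisms for producing centers in polynomial differential
systems}, J. Fixed Point Theory Appl. \textbf{3} (2008), 331--351.

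\bibitem{CoSi} K. Corlette and C. Simpson, \emph{On the classification
of rank-two representations of quasiprojective fundamental groups},
Compos. Math. \textbf{144} (2008), 1271--1331.

\bibitem{Di} N. Dimitrov, \emph{Rapid evolution of complex limit
cycles}, arXiv:1005.1697.

\bibitem{DM} B. Dubrovin and M. Mazzocco, \emph{Monodromy of certain
Painlev\'e-VI transcendents and reflection groups}, Invent. Math.
\textbf{141} (2000), 55--147.

\bibitem{Du} H. Dulac, \emph{D\'etermination et int\'egration d'une
certaine classe d'\'equations diff\'erentielles ayant pour point
singulier un centre}, Bull. Sci. Math. \textbf{32} (1908), 230--252.

\bibitem{vdG} G. van der Geer, \emph{Hilbert Modular Surfaces},
Springer, 1988.

\bibitem{GL} J. Gin\'e and J. Llibre, \emph{On the mechanisms for
producing linear type centers in polynomial differential systems},
Mosc. Math. J. \textbf{18} (2018), 409--420.

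\bibitem{I02} Yu. Ilyashenko, \emph{Centennial history of Hilbert's
16th problem}, Bull. Amer. Math. Soc. \textbf{39} (2002), 301--354.

\bibitem{IY} Yu. Ilyashenko and S. Yakovenko, \emph{Lectures on
Analytic Differential Equations}, Amer. Math. Soc., 2008.

\bibitem{LP} F. Loray and J. V. Pereira, \emph{Transversely projective
foliations on surfaces: existence of minimal form and prescription of
monodromy}, Internat. J. Math. \textbf{18} (2007), 723--747.

\bibitem{LPT} F. Loray, J. V. Pereira and F. Touzet,
\emph{Representations of quasi-projective groups, flat connections and
transversely projective foliations}, J. \'Ec. polytech. Math.
\textbf{3} (2016), 263--308.

\bibitem{Lu} E. Lundberg, \emph{A quartic lower bound for the Hilbert
number}, arXiv:2612.01169.

\bibitem{MP} L. G. Mendes and J. V. Pereira, \emph{Hilbert modular
foliations on the projective plane}, Comment. Math. Helv. \textbf{80}
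(2005), 243--291.

\bibitem{Sc} B. A. Sc\'ardua, \emph{Transversely affine and
transversely projective holomorphic foliations}, Ann. Sci. \'Ecole
Norm. Sup. \textbf{30} (1997), 169--204.

\bibitem{Si} M. F. Singer, \emph{Liouvillian first integrals of
differential equations}, Trans. Amer. Math. Soc. \textbf{333} (1992),
673--688.

\bibitem{Z94} H. \.Zo\l\c{a}dek, \emph{The classification of
reversible cubic systems with center}, Topol. Methods Nonlinear Anal.
\textbf{4} (1994), 79--136.

\bibitem{Z96} H. \.Zo\l\c{a}dek, \emph{Remarks on the classification
of reversible cubic systems with center}, Topol. Methods Nonlinear
Anal. \textbf{8} (1996), 335--342.

\end{thebibliography}

\end{document}
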